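# The structure of Kähler homogeneous spaces of complex Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an arbitrary connected complex Lie group and $H$ a closed complex subgroup. We prove that if $G/H$ admits a Kähler metric, then its fundamental group is virtually nilpotent, and $G/H$ is an iterated homogeneous bundle built from one Cousin group, one Stein manifold and one flag manifold. This answers a question of Akhiezer from 1984 and its Kähler strengthening. We characterize the Kähler spaces $G/H$ for which $H$ lies in no proper parabolic subgroup, and we reduce the Stein problem for all $G/H$ to the algebraic case. The main tool is a dynamical theorem: an action of a connected complex Lie group on a Kähler manifold, compact or not, has zero entropy on compact sets.

## 1. Introduction

Throughout, $G$ is a connected complex Lie group and $H$ is a closed complex subgroup. A manifold is *Kähler* if it admits a Kähler metric, which need not be invariant or complete. A *Cousin group* is a connected complex Lie group without non-constant holomorphic functions. A closed complex subgroup $P\subset G$ is *parabolic* if it contains a maximal connected solvable subgroup, or equivalently if $G/P$ is a flag manifold.

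### Previous results

A main problem of the subject is to determine the Kähler spaces $G/H$. A compact one is the product of a torus and a flag manifold (Borel–Remmert [BR]). The following non-compact cases are understood.

* For $G$ semisimple, $G/H$ is Kähler if and only if $H$ is algebraic (Berteloot–Oeljeklaus [BO]).
* For $G$ solvable, a Kähler $G/H$ is a bundle of Cousin groups over a Stein manifold (Huckleberry–Oeljeklaus [HO], Oeljeklaus–Richthofer [OR2]).
* For $G$ reductive, Gilligan, Miebach and Oeljeklaus [GMO] gave a complete criterion.

For general $G$, structure theorems have needed further hypotheses. Ahmadi and Gilligan [AG] assume $d_{G/H}\le2$, where $d$ is the codimension of the top non-zero homology group with $\mathbb Z_2$ coefficients. Gilligan [Gi2] describes the holomorphic reduction when $G/H$ has a plurisubharmonic exhaustion.

The general difficulty is concentrated in the following question.

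> Suppose $\mathcal O(G/H)=\mathbb C$ and $H$ lies in no proper parabolic subgroup. Is every right $H$-invariant analytic hypersurface of $G$ invariant under the commutator group $G'$ (Akhiezer [Ak])? If $G/H$ is Kähler, is it a Cousin group (Gilligan–Oeljeklaus [GO])?

Besides the semisimple and solvable cases [HuM, BO, Ak, OR2], answers were known under restrictions on the radical $R$:

* $G$ is the direct product of $R$ and a semisimple group [OR1];
* the $R$-orbits are Cousin groups [Gi1];
* $G$ is algebraic and $H\cap R$ is Zariski dense in $R$ [GO];
* $\dim R=2$ and $H$ is discrete [AG].

A test case left open in [GMO] is $(SL_2(\mathbb C)\ltimes\mathbb C^3)/\Gamma$, where $\Gamma$ is one of Margulis's free groups acting properly on $\mathbb R^3$.

### New results

**Theorem A.** *Let $X=G/H$ be Kähler.*

1. *The group $\pi_1(X)$ is finitely generated and virtually nilpotent.*
2. *There are closed complex subgroups $H\subset J\subset P\subset G$ such that*
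$$J/H\ \text{ is a Cousin group},\qquad P/J\ \text{ is Stein},\qquad G/P\ \text{ is a flag manifold}.$$
*One may take for $P$ any parabolic subgroup that is minimal among those containing $H$.*

Any of the three factors may be a point. The Fibration Lemma of [AkG, §2] gives $d_{J/H}+\dim_{\mathbb C}P/J\le d_X$. So Theorem A provides building blocks, as in [AG], for every value of $d_X$.

**Corollary B.** *Both forms of Akhiezer's question have a positive answer.*

We next give criteria. Multiplying by $(\mathbb C^*)^r$ and passing to a finite covering affect neither the Kähler nor the Stein property. By Lemma 3.1, these operations bring every $G/H$ into the form

$(*)$ $\quad X=A/H$, where $A$ is a connected linear algebraic group and $H$ is a closed complex subgroup whose Zariski closure $\bar H$ is connected.

Then $X$ fibres over the algebraic variety $Y=A/\bar H$. The identity component $H^0$ is normal in $\bar H$. The fibre is therefore $N/\Lambda$, where $N$ is the universal covering group of $\bar H/H^0$ and $\Lambda$ is discrete. When $N$ is nilpotent, put
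$$\mathfrak n_0=\operatorname{span}_{\mathbb R}\log\Lambda,\qquad \mathfrak m=\mathfrak n_0\cap i\mathfrak n_0,$$
and let $\kappa$ be the natural map
$$\kappa:\ \mathfrak n_0\to\mathfrak n_0/[\mathfrak n_0,\mathfrak n_0]=H_1(N/\Lambda,\mathbb R)\to H_1(X,\mathbb R).$$

**Theorem C.** *Let $X$ be as in $(*)$.*

1. *If $X$ is Kähler, then $N$ is nilpotent and $\kappa$ is injective on $\mathfrak m$.*
2. *If $Y$ is Stein, these two conditions imply that $X$ is Kähler.*
3. *$X$ is Stein if and only if $N$ is nilpotent, $\mathfrak m=0$, and $Y$ is Stein.*

If the original isotropy group lies in no proper parabolic subgroup, then $Y$ is affine (§5), so parts 1 and 2 give a complete Kähler criterion. We do not obtain a criterion for arbitrary $Y$. The hypothesis in part 2 cannot be dropped: the quotient of $SL_2(\mathbb C)$ by an infinite cyclic unipotent subgroup has $\mathfrak m=0$, but is not Kähler by [BO].

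**Corollary D.**

1. *Let $G$ act holomorphically, with discrete kernel, on a complex manifold. A discrete subgroup of $G$ that preserves a Kähler form is virtually nilpotent. In particular, a complete complex affine manifold $\mathbb C^n/\Gamma$ that is Kähler has virtually nilpotent fundamental group.*
2. *If $A$ is a connected perfect linear algebraic group and $H$ is a Zariski dense closed complex subgroup, then $A/H$ contains no analytic hypersurface.*

For semisimple $A$, part 2 is the theorem of Huckleberry and Margulis [HuM]. Theorem A(1) also settles the problem from [GMO]: the Margulis quotients are never Kähler.

All of this rests on the following theorem.

**Theorem E.** *Let $G$ act holomorphically on a Kähler manifold $(X,\omega)$. Let $F\subset G$ be finite, let $K\subset X$ be compact, and let $\delta,\varepsilon>0$. There is a constant $C$ with the following property. Let $f_1,\dots,f_n\in F$, $g_0=e$ and $g_j=f_j\cdots f_1$. Suppose $\Xi\subset X$ satisfies $g_j\Xi\subset K$ for $0\le j\le n$, and*
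$$\max_{0\le j\le n}\operatorname{dist}(g_jx,g_jy)\ge\delta\qquad\text{for distinct }x,y\in\Xi .$$
*Then $|\Xi|\le Ce^{\varepsilon n}$.*

In particular, the flow of a $\mathbb C$-complete holomorphic vector field on a Kähler manifold has zero topological entropy on every compact invariant set.

For compact $X$, Theorem E follows from Gromov's argument [Gr], because $G$ acts trivially on cohomology. On an open manifold cohomology gives no volume bound. We replace it by an area inequality for curves, combined with polynomial interpolation. The test function in that inequality was suggested by Siciak's cross theorem [Si], and the use of wide strips by Demailly's non-Stein bundle [De].

## 2. Proof of Theorem E

Let $k=\dim X\ge1$. Write each element of $F$ as a product of a fixed number of exponentials. Inserting the partial products enlarges $K$ and multiplies $n$ by a constant. So we may assume $f_j=\exp\xi_j$, with $\xi_j$ in a fixed finite subset of $\mathfrak g$.

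Put $g_j=e$ for $j<0$ and $g_j=g_n$ for $j>n$. In this section, constants $C,c>0$ are independent of $n$, of the sequence $(f_j)$, and of the curves $Z$ below.

### Holomorphic interpolation

**Lemma 2.1.** *There is a holomorphic map $g:\mathbb C\to G$ with the following property. For each $R>0$ and $j\in\mathbb Z$, the map $s\mapsto g(s)g_j^{-1}$ on $|s-j|\le R$ takes values in a compact set and has bounded derivative. The set and the bound are independent of $j$, $n$ and $(f_i)$.*

*Proof.* Let $\chi$ be the entire function $\chi(s)=\pi^{-1/2}\int_{-\infty}^se^{-z^2}dz$, and put
$$g(s)=\exp(\chi(s-n)\xi_n)\cdots\exp(\chi(s-1)\xi_1).$$
Then $g(s)g_j^{-1}=\exp\eta_n(s)\cdots\exp\eta_1(s)$, where
$$\eta_i(s)=\begin{cases}\chi(s-i)\,\xi_i,& i>j,\\ (\chi(s-i)-1)\operatorname{Ad}(g_jg_i^{-1})\xi_i,& i\le j.\end{cases}$$
For $|s-j|\le R+1$ the scalar factors are at most $C_Re^{-(i-j)^2/2}$ in modulus, while $\|\operatorname{Ad}(g_jg_i^{-1})\|\le C^{|i-j|}$. With Cauchy's estimate we obtain $\sum_i(\|\eta_i\|+\|\eta_i'\|)\le C_R$ on $|s-j|\le R$.

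All partial products therefore lie in a fixed closed ball of a left-invariant Riemannian metric. This ball is compact, and the product rule bounds the derivative. ∎

### An area inequality

Fix compact sets $K_1,K_2$ with $K\subset\operatorname{int}K_1$ and $K_1\subset\operatorname{int}K_2$. Let $B\subset X$ be a coordinate ball, identified with the unit ball of $\mathbb C^k$ by a chart defined near $\bar B$. For an algebraic curve $Z\subset\mathbb C^k$ put
$$Z_*=\{z\in Z:\ |z|\le\tfrac13,\ \ g_iz\in K_1\text{ for }0\le i\le n\}.$$

**Lemma 2.2.** *For each $\varepsilon>0$ there is $C$ such that*
$$\int_{Z_*}g_j^*\omega\le C(n+1)e^{6\varepsilon n}\deg Z\qquad(0\le j\le n).$$

*Proof.* Let $\nu:\Sigma\to B$ be the normalization of $Z\cap\{|z|<r_0\}$, where $r_0\in(\frac34,1)$ is chosen so that $\Sigma$ has smooth boundary. Its Euclidean area is at most $C\deg Z$. The compact set $\Sigma_*=\nu^{-1}(Z_*)$ lies in the open set
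$$O=\{t\in\Sigma:\ |\nu(t)|<\tfrac12,\ \ g_i\nu(t)\in\operatorname{int}K_2\text{ for all }i\}.$$

*A function on $\Sigma$.* Choose a smoothly bounded compact neighbourhood $E\subset O$ of $\Sigma_*$. Let $a_0$ be the continuous function on $\bar\Sigma$ that is $0$ on $E$, is $1$ on $\partial\Sigma$, and is harmonic on $\Sigma\setminus E$. On each of the finitely many components of $\Sigma\setminus E$, it is either identically zero or positive. Hence $\{0<a_0\le\eta\}\subset O$ for some $\eta\in(0,1)$.

Let $\theta$ be smooth and convex, zero near $0$ and affine on $[\eta,1]$, with $\theta(1)=1$. Then $a=\theta\circ a_0$ is smooth and subharmonic, and $0\le a\le1$. It vanishes near $\Sigma_*$ and tends to $1$ at $\partial\Sigma$, and $dd^ca$ is supported in $O$. Fix a cutoff function $\psi$ on $\mathbb C^k$, supported in $|z|<\frac34$ and equal to $1$ on $|z|\le\frac12$. Then
$$\int_\Sigma dd^ca=\int_\Sigma a\,dd^c(\psi\circ\nu)\le C\deg Z.\tag{1}$$

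*A function on a strip.* The function $\zeta=\tanh(\varepsilon s)$ maps the strip $W=\{|\operatorname{Im}s|<\pi/(4\varepsilon)\}$ biholomorphically onto the unit disc. For $\varepsilon s=x+iy$ we have
$$1-|\zeta|^2=\frac{2\cos2y}{\cosh2x+\cos2y},\qquad|\zeta|\ge\tanh|x|.$$
Let $b\ge0$ be a smooth subharmonic regularization of $\max(0,1+\log|\zeta|)$ that equals $1+\log|\zeta|$ for $|\zeta|\ge\frac12$.

Consider the discs $\Delta_j=\{s:|\varepsilon(s-j)-2|\le\frac12\}$ for $0\le j\le n$. On them $|\zeta|>\frac12$ and $1-|\zeta|\ge2c_0e^{-2\varepsilon n}$, with an absolute constant $c_0\in(0,\frac14)$. Put
$$r=1-c_0e^{-2\varepsilon n},\qquad\ell=1+\log r<1,\qquad W_r=\{s\in W:|\zeta|\le r\}.$$
On $\Delta_j$ we have
$$\ell-b\ge r-|\zeta|\ge c\,e^{-2\varepsilon n},\qquad|\nabla b|=\varepsilon\,\frac{|1-\zeta^2|}{|\zeta|}\ge c\,e^{-2\varepsilon n}.\tag{2}$$
Also $W_r\subset\{|\operatorname{Re}s|\le n+C\}$, so $W_r$ has area at most $C(n+1)$.

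*Stokes' formula.* On the complex surface $\Sigma\times W$ put
$$\Phi(t,s)=g(s)\nu(t),\qquad\Omega=\Phi^*\omega,\qquad\rho(t,s)=a(t)+b(s).$$
The form $\Omega$ is closed and semipositive. The function $(\ell-\rho)_+^3$ is $C^2$ and is supported in the compact set $\{a\le\ell\}\times W_r$. Hence $\int dd^c\big((\ell-\rho)_+^3\big)\wedge\Omega=0$, that is,
$$2\int(\ell-\rho)_+\,d\rho\wedge d^c\rho\wedge\Omega=\int(\ell-\rho)_+^2\,(dd^ca+dd^cb)\wedge\Omega.\tag{3}$$

We bound the right side using $(\ell-\rho)_+\le1$. Let $t\in\operatorname{supp}dd^ca$, so that $g_i\nu(t)\in K_2$ for all $i$. Write $\Phi(t,s)=(g(s)g_i^{-1})\,g_i\nu(t)$, with $i$ an integer nearest to $\operatorname{Re}s$. Lemma 2.1 gives $|\partial_s\Phi(t,s)|\le C$ on $W$. Thus $\int_{\{t\}\times W_r}\Omega\le C(n+1)$. By (1), the term containing $dd^ca$ is at most $C(n+1)\deg Z$.

The measure $dd^cb$ is fixed and has compact support. On its support $g(s)$ stays in a fixed compact set, so $\int_{\Sigma\times\{s\}}\Omega\le C\deg Z$. The term containing $dd^cb$ is therefore at most $C\deg Z$.

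The integrand on the left of (3) is non-negative. On $\Sigma_*\times\Delta_j$ we have $\rho=b$ and $d\rho=db$. For $s\in\Delta_j$ the element $g(s)g_j^{-1}$ lies in a fixed compact set, so it distorts $\omega$ on $K_1$ by a bounded factor. By (2), the left side is at least $c\,e^{-6\varepsilon n}\int_{Z_*}g_j^*\omega$. ∎

### Counting

**Lemma 2.3.** *For each integer $D\ge1$, a generic configuration of $D^k$ points in $\mathbb C^k$ lies on an algebraic curve of degree at most $(kD)^{k-1}$.*

*Proof.* Let $\mathcal V$ be the space of polynomials of degree less than $D$ in each variable. Suppose that evaluation at the points is an isomorphism $\mathcal V\to\mathbb C^{D^k}$. Then there are unique polynomials $P_l\in z_l^D+\mathcal V$, for $1\le l\le k$, vanishing at all the points. Their coefficients depend rationally on the points. Suppose also that $dP_1,\dots,dP_k$ are independent at each point.

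These two conditions are Zariski open. They hold for the grid $\{1,\dots,D\}^k$, where $P_l=\prod_{m=1}^D(z_l-m)$, so they hold generically.

The components of $\{P_1=\dots=P_{k-1}=0\}$ through the points are then curves. By Bézout's inequality their total degree is at most $(kD)^{k-1}$. ∎

*Proof of Theorem E.* Cover $K$ by finitely many balls of the form $\frac14B$. It suffices to treat $\Xi\subset\frac14B$. After enlarging $K$ and halving $\delta$, the hypotheses persist under small perturbations of $\Xi$. We choose $K_1,K_2$ after this enlargement.

Let $D^k\le|\Xi|<(D+1)^k$. Keep $D^k$ of the points and perturb them so that they lie on a curve $Z$ as in Lemma 2.3.

By compactness, each $y\in K$ is the centre of a coordinate unit ball $V_y\subset K_1$ of diameter less than $\delta/4$, on which $\omega$ is at least $c$ times the Euclidean form. We may also require $V_y\subset\frac13B$ when $y\in\frac14B$. For each of our points $x$, put
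$$Z_x=\{z\in Z\cap B:\ g_jz\in V_{g_jx}\text{ for }0\le j\le n\}.$$
These are pairwise disjoint subsets of $Z_*$.

Following [Gr], embed $Z_x$ by $z\mapsto(g_0z,\dots,g_nz)$. The image is a closed analytic curve through the origin of $\prod_jV_{g_jx}\subset\mathbb C^{k(n+1)}$, and this product contains the unit ball. By Lelong's inequality the curve has Euclidean area at least $\pi$. Hence $\sum_j\int_{Z_x}g_j^*\omega\ge c$.

Summing over $x$ and applying Lemma 2.2 gives
$$cD^k\le C(n+1)^2e^{6\varepsilon n}D^{k-1}.$$
So $|\Xi|\le C(n+1)^{2k}e^{6k\varepsilon n}$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## 3. Discrete isotropy

We first recall the Hochschild–Mostow hull [HM].

**Lemma 3.1.** *A simply connected complex Lie group $G$ is a closed normal subgroup of a connected linear algebraic group $A=T\ltimes G$, where $T\cong(\mathbb C^*)^r$ and $A'=G'$. In particular, $A/H$ is biholomorphic to $T\times G/H$.*

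*Proof.* Take a faithful holomorphic representation of $G$, and add to it a faithful unipotent representation of $G/G'\cong\mathbb C^q$. Let $A$ be the Zariski closure of the image. By Chevalley's theorem, $A'=G'$.

Write $A/A'=T_1\times V$, with $T_1$ a torus and $V$ a vector group. The linear map $G/G'\to V$ is surjective by Zariski density, and injective because of the added summand. So $G/G'$ is a closed complement to $T_1$.

A maximal torus of $A$ maps onto $T_1$. The kernel is a maximal torus of $A'$, hence connected. Take for $T$ a complementary subtorus. ∎

**Theorem 3.2.** *If $\Gamma\subset G$ is discrete and $G/\Gamma$ is Kähler, then $\Gamma$ is finitely generated and virtually nilpotent.*

We use the following published results.

* A linear group in characteristic zero is virtually solvable or contains a non-abelian free group [Ti].
* A discrete subgroup of a connected solvable Lie group is polycyclic [Ra, Ch. III]. A polycyclic group is virtually nilpotent or has exponential growth [Wo].
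* A connected Lie group has polynomial growth if all eigenvalues of its adjoint representation have modulus one [Gu, Je].
* For a Zariski dense subgroup of a connected semisimple real linear group, the closure of the union of the rays through its Jordan projections has non-empty interior in the Weyl chamber [Be].

*Proof.* Passing to the universal covering and using Lemma 3.1, we may assume that $G$ is linear algebraic. A virtually solvable discrete subgroup of $G$ is virtually polycyclic, hence finitely generated.

It remains to suppose that $\Gamma$ is not virtually nilpotent and derive a contradiction. We may replace $\Gamma$ by a subgroup, since coverings of Kähler manifolds are Kähler.

**Step 1: a regular element.** Regard $G$ as a real algebraic group, and let $L$ be the real Zariski closure of $\Gamma$. We may assume that $L$ is Zariski connected and that one of the following holds:

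(i) $L$ is solvable and $\Gamma$ is polycyclic of exponential growth;

(ii) the Lie algebra $\mathfrak l$ is perfect and $\Gamma$ is non-abelian free.

To reach (ii), pass to a free subgroup, then to a subgroup of finite index, then to a late term of the derived series.

Let $S$ be a maximal $\mathbb R$-split torus of $L$, with Lie algebra $\mathfrak s$. The hyperbolic part of any $\gamma\in L$ is conjugate to $\exp\lambda(\gamma)$ with $\lambda(\gamma)\in\mathfrak s$. We claim that some $\gamma\in\Gamma$ satisfies
$$\chi(\lambda(\gamma))\ne0\quad\text{for every non-zero weight $\chi$ of $\mathfrak s$ on $\mathfrak l$}.\tag{4}$$

In case (ii), the quotient of $L$ by its unipotent radical is semisimple. Up to the Weyl group, $\lambda(\gamma)$ is the Jordan projection of the image of $\gamma$ in this quotient. Benoist's theorem gives (4).

In case (i), $\lambda$ is a homomorphism. Each $e^{2\chi\circ\lambda}$ is the squared modulus of an eigenvalue character of $\operatorname{Ad}$, so it is a non-trivial real algebraic character of $L$. By Zariski density, each $\chi\circ\lambda:\Gamma\to\mathbb R$ is non-zero. Finitely many non-zero homomorphisms to $\mathbb R$ are simultaneously non-zero at some element. This proves the claim.

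Conjugate $S$ so that it contains the hyperbolic part $\exp\lambda(\gamma)$ of $\gamma$. Let $M$ be the centralizer of $S$ in $L$. It has finitely many components, and the hyperbolic part of each of its elements lies in the central torus $S$. Hence $M$ has polynomial growth.

The discrete group $\Gamma$ contains a finitely generated subgroup of exponential growth, so $M\ne L$. Thus non-zero weights exist. After inverting $\gamma$ if necessary, one of them is positive on $\lambda(\gamma)$.

Let $U^+$ and $U^-$ be the unipotent subgroups belonging to the weights that are positive and negative on $\lambda(\gamma)$. Both are normalized by $M$, and $U^+\ne\{e\}$. By (4), multiplication identifies $U^-\times M\times U^+$ with a Zariski open subset of $L$ [CGP, Prop. 2.1.8].

Again by (4), $M$ has finite index in the centralizer of $\exp\lambda(\gamma)$. So we may replace $\gamma$ by a positive power lying in $M$. Conjugation by $\gamma$ contracts $U^-$, and conjugation by $\gamma^{-1}$ contracts $U^+$.

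**Step 2: ping-pong and shadowing.** Put $\beta_0=e$. By Zariski density, choose $\beta_1\in\Gamma$ in $U^-MU^+\setminus U^-M$. For $x$ in a small compact neighbourhood $V$ of $e$ in $U^+$, we have continuous decompositions
$$x\beta_i=v_i(x)\,m_i(x)\,u_i(x)\in U^-MU^+\qquad(i=0,1),$$
and $u_0(V)\cap u_1(V)=\emptyset$.

Put $B^+=u_0(V)\cup u_1(V)$, and let $B^-$ be a compact neighbourhood of $e$ in $U^-$. Replace $\gamma$ by a high power, so that
$$\gamma^{-1}B^+\gamma\subset V,\qquad\gamma\,v_i(x)\,m_i(x)B^-m_i(x)^{-1}\gamma^{-1}\subset B^-\quad(x\in V).$$

Set $\alpha_i=\gamma\beta_i\in\Gamma$. For $x\in B^+$ and $x'=\gamma^{-1}x\gamma$, put
$$\phi_i(x)=u_i(x'),\qquad p_i(x)=\gamma\,v_i(x')m_i(x'),\qquad\mu_i(x)=\gamma\,m_i(x')\in M.$$
Then
$$x\alpha_i=p_i(x)\phi_i(x),\qquad p_i(x)B^-\subset B^-\mu_i(x).\tag{5}$$
The maps $\phi_0,\phi_1:B^+\to B^+$ have disjoint images. They are injective, being restrictions of right translations of $(U^-M)\backslash L$.

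For a word $w\in\{0,1\}^l$, define $x_l=e$ and, going backwards, $x_{j-1}=\phi_{w_j}(x_j)$. Put
$$x_w=x_0,\qquad\alpha_{w,j}=\alpha_{w_j}\cdots\alpha_{w_1},\qquad c_{w,j}=\mu_{w_j}(x_j)\cdots\mu_{w_1}(x_1).$$
Induction using (5) gives
$$x_j\alpha_{w,j}=p_{w_j}(x_j)\cdots p_{w_1}(x_1)\,x_w\ \in\ B^-c_{w,j}\,x_w\qquad(0\le j\le l).\tag{6}$$
For $j=l$, this shows that $\alpha_{w,l}$ determines $x_w=\phi_{w_1}\circ\dots\circ\phi_{w_l}(e)$, which in turn determines $w$. So the $2^l$ elements $\alpha_{w,l}$ are distinct.

**Step 3: many words follow one path.** Let $Q$ be a compact symmetric neighbourhood of $e$ in $M$ containing $\mu_0(B^+)\cup\mu_1(B^+)$. By polynomial growth, there are an integer $q\geq1$ and a set $F\subset M$ with
$$Q^{q+1}\subset QF,\qquad|F|\le2^{q-1}.$$

Let $w$ have length $qn$. We can choose $f_1,\dots,f_n\in F$ so that $g_j=f_j\cdots f_1$ satisfies $c_{w,qj}\in Qg_j$ for all $j$. Indeed, if $c_{w,qj}\in Qg_j$, then $c_{w,q(j+1)}\in Q^{q+1}g_j\subset QFg_j$.

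There are $2^{qn}$ words and at most $2^{(q-1)n}$ sequences $(f_j)$. Hence some set $\mathcal W$ of at least $2^n$ words shares one sequence. Put $\mathcal C=Q(B^-)^{-1}B^+$, a compact set independent of $n$. By (6),
$$g_jx_w\in\mathcal C\,\alpha_{w,qj}\qquad(w\in\mathcal W,\ 0\le j\le n).\tag{7}$$
So the points $y_w=x_w\Gamma$ of $G/\Gamma$ satisfy $g_jy_w\in K:=\mathcal C\Gamma/\Gamma$.

**Step 4: separation.** Since $K$ is compact and $\Gamma$ is discrete, we can choose, independently of $n$:

* a neighbourhood $O$ of $e$ in $G$ on which $h\mapsto hy$ is injective for every $y\in K$;
* a compact neighbourhood $O'\subset O$ of $e$ with $fO'f^{-1}\subset O$ for all $f\in F$;
* a number $\delta>0$ such that $y'\in O'y$ whenever $y,y'\in K$ are at distance less than $\delta$.

Suppose $w,w'\in\mathcal W$ satisfy $\operatorname{dist}(g_jy_w,g_jy_{w'})<\delta$ for all $j$. Write $g_jy_{w'}=h_jg_jy_w$ with $h_j\in O'$. Injectivity on $O$ gives $h_{j+1}=f_{j+1}h_jf_{j+1}^{-1}$, and hence $g_nh_0=h_ng_n$.

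We have $x_{w'}=h_0x_w\sigma$, with $\sigma$ in the finite set $\Gamma\cap(O'B^+)^{-1}B^+$. Therefore $g_nx_{w'}=h_ng_nx_w\sigma$. By (7),
$$\alpha_{w',qn}=\sigma'\alpha_{w,qn}\,\sigma,$$
with $\sigma'$ in the finite set $\Gamma\cap\mathcal C^{-1}O'\mathcal C$.

By Step 2, the number of such $w'$ for a given $w$ is bounded independently of $n$. So at least $c\,2^n$ of the points $y_w$ form a set $\Xi$ as in Theorem E, with $F,K,\delta$ and $c>0$ independent of $n$. This contradicts Theorem E for $\varepsilon<\log2$. ∎

## 4. Proof of Theorem C

We work in the setting $(*)$. Closed subgroups between $H$ and $\bar H$ correspond to closed subgroups between $\Lambda$ and $N$.

When $N$ is nilpotent we use Malcev's theory [Ra, Ch. II]. The space $\mathfrak n_0$ is a real Lie algebra, $\Lambda$ is cocompact in $N_0=\exp\mathfrak n_0$, and $\log\Lambda$ defines a rational structure on $\mathfrak n_0$.

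We also use the theorem of Matsushima and Morimoto [MM] that the total space of a holomorphic principal $(\mathbb C^*)^l$-bundle is Stein if and only if its base is Stein. The nilmanifold arguments in the next two lemmas adapt ideas from [GH] and [OR2].

**Lemma 4.1.** *If $X$ is Kähler, then $N$ is nilpotent and $\mathfrak m$ is central in $\mathfrak n_0$.*

*Proof.* The fibre $N/\Lambda$ is Kähler, so $\Lambda$ is virtually nilpotent by Theorem 3.2. The representation of $\bar H$ on $\operatorname{Lie}(\bar H)/\mathfrak h$ is algebraic. Its image $\operatorname{Ad}N$ is therefore a connected algebraic group in which $\operatorname{Ad}\Lambda$ is Zariski dense. Hence $\operatorname{Ad}N$ is nilpotent, and so is $N$.

Lift a Kähler form to $N$ and average its right translates over $N_0/\Lambda$. The result is a right $N_0$-invariant Kähler form. Its value at $e$ restricts to an alternating form $c$ on $\mathfrak n_0$ with
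$$c([x,y],z)+c([y,z],x)+c([z,x],y)=0.\tag{8}$$
The complex subspace $\mathfrak m$ is an ideal of $\mathfrak n_0$. On it we have $c(ix,iy)=c(x,y)$, and $c(x,ix)>0$ for $x\ne0$.

For $x,y,z\in\mathfrak m$, replacing $(x,y)$ by $(ix,iy)$ changes the sign of the first term of (8) and fixes the other two. Hence $[\mathfrak m,\mathfrak m]=0$.

Now (8) says that $\operatorname{ad}z|_{\mathfrak m}$ is skew-Hermitian for every $z\in\mathfrak n_0$. It is also nilpotent, so it is zero. ∎

**Lemma 4.2.** *Suppose $N$ is nilpotent and $\mathfrak m$ is central in $\mathfrak n_0$. There is a closed complex subgroup $J$, with $H\subset J\subset\bar H$, such that:*

1. *$X\to A/J$ is a principal bundle whose group $C=J/H$ is a Cousin group, and $C$ is trivial exactly when $\mathfrak m=0$;*
2. *$A/J$ is Stein if and only if $Y$ is Stein;*
3. *every element of $A$ that normalizes $H$ normalizes $J$.*

*Proof.* We first show that $\mathfrak n=\mathfrak n_0+i\mathfrak n_0$. Otherwise this subalgebra lies in an ideal of codimension one. That gives a non-zero holomorphic homomorphism $\bar H\to\mathbb C$ vanishing on $H$. Such a homomorphism factors through $\bar H/\bar H'\cong(\mathbb C^*)^a\times\mathbb C^b$, and is trivial on the first factor and linear on the second. So it is algebraic, which contradicts the Zariski density of $H$ in $\bar H$.

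Let $\mathfrak j_0$ be the smallest rational subspace of $\mathfrak n_0$ containing $\mathfrak m$, and put $\mathfrak j=\mathfrak j_0+i\mathfrak j_0$. The centre of $\mathfrak n_0$ is rational, so $\mathfrak j$ is central in $\mathfrak n$.

Suppose $x+iy=u+iv$ with $x,y\in\mathfrak n_0$ and $u,v\in\mathfrak j_0$. Then $x-u=i(v-y)\in\mathfrak m$, so $x,y\in\mathfrak j_0$. Thus $\mathfrak n/\mathfrak j$ is the complexification of $\mathfrak n_0/\mathfrak j_0$. The image of $\Lambda$ in $N/\exp\mathfrak j$ is a lattice in the real form $N_0/\exp\mathfrak j_0$. In particular, $\exp(\mathfrak j)\Lambda$ is closed. Let $J$ be the corresponding subgroup of $\bar H$. The construction is canonical, which gives part 3.

We have $C=\mathfrak j/\Lambda_J$, where $\Lambda_J=\mathfrak j\cap\log\Lambda$ is a lattice in $\mathfrak j_0$. The image of $\mathfrak m$ is dense in the compact torus $C_c=\mathfrak j_0/\Lambda_J$. By Liouville's theorem, a holomorphic function on $C$ is constant on that image. It is then constant on $C_c$, and so on $C$. This proves part 1.

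Choose a flag of rational ideals from $\mathfrak j_0$ to $\mathfrak n_0$ with one-dimensional central quotients. Their complexifications factor $A/J\to Y$ into principal bundles with group $\mathbb C/\mathbb Z\cong\mathbb C^*$. Part 2 follows from [MM]. ∎

*Proof of Theorem C(1).* Apply Lemmas 4.1 and 4.2. Average a Kähler form $\omega$ on $X$ over the principal action of the compact torus $C_c$. Identify elements of $\mathfrak j_0$ with their vector fields on $X$.

For $x\in\mathfrak j_0$ the form $\iota_x\omega$ is closed and $C_c$-invariant. For $y\in\mathfrak j_0$, its period on $\kappa(y)$ equals $\omega(x,y)$ at the base point. This is clear for $y\in\Lambda_J$, and follows in general by linearity. If $0\ne y\in\mathfrak m$ and $x=iy$, the period is non-zero. Hence $\kappa(y)\neq0$. ∎

*Proof of Theorem C(2).* We have $[\mathfrak n_0,\mathfrak m]\subset\mathfrak m\cap\ker\kappa=0$. So Lemma 4.2 applies, and $A/J$ is Stein.

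Let $m=\dim_{\mathbb C}\mathfrak m$. Choose $2m$ classes in $H^1(X,\mathbb Z)$ whose pullbacks by $\kappa$ restrict to real coordinates on $\mathfrak m$. Let $\Pi\subset\mathfrak m$ be the lattice of points with integer coordinates. The same classes define a projection $\mathfrak j_0\to\mathfrak m$. Its kernel $\mathfrak k$ is rational, and it maps $\Lambda_J$ onto a subgroup of finite index in $\Pi$.

Since $\mathfrak j=\mathfrak m\oplus\mathfrak k\oplus i\mathfrak k$, we obtain a surjective holomorphic homomorphism $C\to E:=\mathfrak m/\Pi$. Its kernel $C_0$ has finitely many components, and its identity component is isomorphic to some $(\mathbb C^*)^l$.

Consider the principal $E$-bundle $X/C_0\to A/J$. Its Chern classes are the transgressions of the classes in $H^1(E,\mathbb Z)$. By construction, the pullbacks of these classes to $C$ extend to $X$. By naturality the transgressions vanish. Since $A/J$ is Stein, the bundle has a holomorphic section.

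The preimage $X_0\subset X$ of this section is a principal $C_0$-bundle over $A/J$, so it is Stein. Moreover,
$$X\cong X_0\times_{C_0}C\cong(X_0\times\mathfrak m)/\Pi .$$
Here $\Pi$ acts on $\mathfrak m$ by translations, and on $X_0$ through the compact group $C_0\cap C_c$. Average a Kähler form on $X_0$ over this compact group and add a flat Kähler form on $\mathfrak m$. The sum descends to $X$. ∎

*Proof of Theorem C(3).* If $X$ is Stein, it is Kähler, so both lemmas apply. A Cousin group contained in a Stein manifold is a point. Hence $\mathfrak m=0$, $J=H$, and $Y$ is Stein. The converse is Lemma 4.2 with $\mathfrak m=0$. ∎

## 5. Proofs of Theorem A and the corollaries

*Proof of Theorem A.* For part 1, take $G$ simply connected, so that $\pi_1(X)=H/H^0$. Let $A=T\ltimes G$ be as in Lemma 3.1, and put $H_1=H\cap\bar H^0$. Then $H_1$ is normal of finite index in $H$, and $A/H_1$ is a Kähler space of the form $(*)$. By Lemma 4.1 its group $\Lambda$ is finitely generated and nilpotent. So is its quotient $H_1/H^0$. This proves part 1.

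For part 2, let $P$ be minimal among the parabolic subgroups containing $H$. It is connected, $P/H$ is Kähler, and parabolic subgroups of $P$ are parabolic in $G$. Replacing $G$ by the universal covering of $P$, we may assume that $H$ lies in no proper parabolic subgroup. Define $A$ and $H_1$ as above.

We claim that $Y=A/\bar H^0$ is affine. Write $R_u$ for the unipotent radical. Suppose the image of $R_u(\bar H)$ in $A/R_u(A)$ is non-trivial. By the Borel–Tits theorem [Hum, §30.3], its normalizer lies in a proper parabolic subgroup. So $\bar H$ lies in a proper parabolic subgroup $P_A$ of $A$. Since $G$ contains $A'$, it acts transitively on $A/P_A$. Thus $G\cap P_A$ is a proper parabolic subgroup of $G$ containing $H$, a contradiction.

Hence $R_u(\bar H)\subset R_u(A)$. The variety $A/R_u(\bar H)$ is then the product of a Levi subgroup of $A$ and the affine space $R_u(A)/R_u(\bar H)$. Its quotient $Y$ by the reductive group $\bar H^0/R_u(\bar H)$ is affine. This proves the claim, and the argument did not use the Kähler hypothesis.

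Lemmas 4.1 and 4.2 now give $J_1\subset\bar H^0$ such that $J_1/H_1$ is a Cousin group and $A/J_1$ is Stein. The group $H$ normalizes $J_1$, and we put $J=J_1H$. Then $J/H=J_1/H_1$. The manifold $A/J$ is finitely covered by $A/J_1$, so it is Stein.

The holomorphic map $A/H\to A/G\cong(\mathbb C^*)^r$ is constant on the Cousin group $J/H$. Hence $J\subset G$. Finally, $G/J$ is a closed submanifold of $A/J$, so it is Stein. ∎

The passage from hypersurfaces to Kähler forms is a known smoothing argument (see [BO, OR2]). We include it for completeness.

**Lemma 5.1.** *Let $I$ be the group of all $g\in G$ such that $Dg=D$ for every right $H$-invariant analytic hypersurface $D\subset G$. Then $I$ is a closed complex subgroup containing $H$, and $G/I$ is Kähler.*

*Proof.* The first assertion holds because $I$ is an analytic subset of $G$. For such a $D$ and $0\le\psi\in C_c^\infty(G)$, consider the average $\int_G\psi(g)[gD]\,dg$ of currents of integration, with respect to left Haar measure. It descends to a smooth closed semipositive $(1,1)$-form on $G/I$. This family of forms is $G$-invariant.

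Suppose $\xi\in\mathfrak g$ lies in the kernel of all these forms at $e$. Then the left-invariant holomorphic vector field $\xi$ lies in their kernels everywhere on $G$. Letting $\psi$ tend to the Dirac mass at $e$ gives $\iota_\xi[D]=0$. So $\xi$ is tangent to every $D$, and $\xi\in\operatorname{Lie}(I)$.

A finite sum of the forms is therefore positive at the base point of $G/I$. A countable sum of its translates, with rapidly decreasing positive coefficients, is a Kähler form. ∎

*Proof of Corollary B.* Suppose first that $G/H$ is Kähler. In Theorem A we have $P=G$. The Stein manifold $G/J$ has only constant holomorphic functions, so it is a point. Hence $G/H$ is a Cousin group.

In general, this applies to the space $G/I$ of Lemma 5.1, which inherits both hypotheses. Holomorphic vector fields on a Cousin group are translation-invariant, so they commute. Hence $G'$ acts trivially on $G/I$. This means $G'\subset I$, which is Akhiezer's assertion. ∎

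*Proof of Corollary D.* For part 1, call the manifold $Z$. Choose $z_1,\dots,z_r\in Z$ such that no non-zero vector field from $\mathfrak g$ vanishes at all of them. The map $g\mapsto(gz_1,\dots,gz_r)$ is an equivariant immersion $G\to Z^r$. If $\Gamma$ preserves a Kähler form on $Z$, the product form pulls back to a left $\Gamma$-invariant Kähler form on $G$. So $\Gamma\backslash G\cong G/\Gamma$ is Kähler, and Theorem 3.2 applies.

For part 2, the group $I$ of Lemma 5.1 is Zariski dense in $A$. By Lemma 4.1, $A/I^0$ is nilpotent. Since $A$ is perfect, $I=A$. No non-empty hypersurface is invariant under all of $A$. ∎
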